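\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{nt}{Remark}
\newtheorem{Th}{Theorem}

\newcommand{\proof}{\noindent{\bf Proof.\ }}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\lto}{\longrightarrow}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Point charges and thermal stability of translation-invariant
stabilizer codes.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine which logical operators of a translation-invariant Pauli
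stabilizer code in any dimension $D$ are thermally stable. At low
temperature the relaxation time of a logical operator is either bounded or
at least exponential in the size $L$ of the torus, and the point charges of
the code decide which case occurs. This gives an algebraic criterion for
self-correction and the sharp bound $O(L^{D-4})$ for the number of stable
qudits.
\end{abstract}

\section{Introduction}

The aim of this note is to decide which translation-invariant stabilizer
codes are self-correcting, i.e., keep quantum information in contact with a
heat bath without active error correction. We allow any dimension $D$ and
any finite range of interaction.

The basic example is the toric code on a torus of side $L$. For $D=2$ a
string of errors violates only the two checks at its ends. These ends move
freely, and the encoded information relaxes in a time independent of $L$,
see~\cite{AFH}. For $D=4$ the violated checks form closed loops, and at low
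temperature the relaxation time is exponential in $L$,
see~\cite{DKLP}, \cite{AHHH}.

A general code is described by modules over a ring of Laurent polynomials,
as was shown by J.~Haah in~\cite{H}. A point charge is a finite
configuration of violated checks which satisfies all local relations among
the checks, but is not created by a finite error. Such charges can be
immobile, they can coexist with extended excitations, and the number of
encoded qudits can depend on $L$ in an irregular way. From the point charges
we construct, by linear algebra, a space $F_L$ of logical operators, which we
call fragile.

Our main result is theorem~\ref{th1}. If a logical operator does not commute
with $F_L$, then at every positive temperature it relaxes in a time bounded
independently of $L$, however it is dressed by a function of the syndrome.
If it commutes with $F_L$, then at low temperature it has a dressing which
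survives for a time exponential in $L$. We deduce in theorem~\ref{th2} that a
code protects all its logical operators on all large tori if and only if it
has no local logical operators and no point charges. In theorem~\ref{th3} we
prove that an arbitrary code protects $O(L^{D-4})$ qudits.

The problem of characterizing self-correcting Hamiltonians is discussed in
the survey~\cite{BLPSW}. The general results known to us are mostly about
the energy barrier. It is bounded in dimension two~\cite{BT}, and also in
dimension three when the number of encoded qubits does not depend on the
size~\cite{Y}. A point charge can be isolated with a logarithmic
barrier~\cite{H}, and a generalized barrier bounds the relaxation time from
above~\cite{T}. But the barrier does not determine the relaxation time,
see~\cite{BH}, \cite{SY}. Positive results were obtained for particular
families, or under conditions on the local relations among the checks,
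see~\cite{AHHH}, \cite{BCHM}, \cite{BGL}. As far as we know, a necessary and
sufficient condition in arbitrary dimension was not known.

We use several known ideas. The description of charges by a torsion module,
and the use of Frobenius powers to move them, are due to Haah~\cite{H}.
Dressed observables and the Peierls estimate for them come
from~\cite{AHHH}. We represent the Gibbs measure by random sets of checks as
in~\cite{ES}, and the observation that such sets can absorb charges was made
by M.~B.~Hastings~\cite{Ha}. Dirichlet forms are compared by the method of
paths~\cite{DS}. The main step is a branching procedure which absorbs an
arbitrary charge and whose energy cost has a finite exponential moment.

Throughout, stability is understood in the sense of~\cite{AHHH}: the
syndrome is in thermal equilibrium, and we measure the decay of dressed
logical operators. The negative half of theorem~\ref{th1} also has a
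consequence for a system started in a ground state, see remark~\ref{rem2}.
We do not prove the positive half for that initial condition.

\section{Thermal stability of codes}
\subsection{Constructions}

\subsubsection{Codes and syndromes}

Let $p$ be a prime, $\zeta=e^{2\pi i/p}$ and
$R=\F_p[x_1^{\pm1},\ldots,x_D^{\pm1}]$. The bar denotes the involution
$x^y\mapsto x^{-y}$, where $y\in\Z^D$. We regard elements of $R^n$ as finitely
supported functions $\Z^D\to\F_p^n$. Points of $\Z^D$ and of
$\Lambda=(\Z/L)^D$ are called sites, and distances are taken in the
sup-norm. We put
$$
\gb_L=(x_1^L-1,\ldots,x_D^L-1), \qquad M_L=M/\gb_LM
$$
for any $R$-module $M$. Thus $R_L$ is the group algebra of $\Lambda$. We
denote by $\tr\colon R_L\to\F_p$ the coefficient of $1$. Let
$\Omega=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ be the
standard symplectic matrix of size $2q$.

\begin{defin}
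A code with $q$ qudits and $t$ checks per site is a $2q\times t$ matrix
$\sigma$ over $R$ such that $\bar\sigma^T\Omega\sigma=0$. We attach to it
\begin{enumerate}
\item the module of errors $P=R^{2q}$ and its submodule of stabilizers
$S=\sigma R^t$,
\item the module $E=R^t$ and the syndrome map
$\eps=\bar\sigma^T\Omega\colon P\to E$,
\item the image $G_L$ of $S$ in $P_L$ and the space of logical operators
$Z_L=\ker(\eps\colon P_L\to E_L)$.
\end{enumerate}
\end{defin}

The space $P_L$ has the symplectic form
$\langle e,e'\rangle=\tr(\bar e^T\Omega e')$, and $Z_L=G_L^\perp$. Its
elements label the Pauli operators $U_e$ on
$(\mathbb{C}^p)^{\otimes qL^D}$, with
$U_eU_{e'}=\zeta^{\langle e,e'\rangle}U_{e'}U_e$. The checks are the Pauli
operators of the translates of the columns of $\sigma$. They are indexed by
$\Lambda\times\{1,\ldots,t\}$ and commute. We choose their phases so that
they have a common fixed vector. The Hamiltonian is the sum of the
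projections onto the orthogonal complements of their fixed spaces.

For $s\in E_L$ or $s\in E$ let $V(s)$ be the set of nonzero coordinates of
$s$, i.e., the set of violated checks, and let $|s|$ be its cardinality. The
operator $U_e$ takes a ground state to a state with syndrome $\eps e$ and
energy $|\eps e|$.

\subsubsection{Relaxation rates}

A move is a nonzero element of $P_L$, or of $P$, supported at one site. We
fix an inverse temperature $0<\beta<\infty$ and denote by $\mu$ the
probability measure on $P_L$ proportional to $\exp(-\beta|\eps e|)$. We
consider a Markov generator
\begin{equation}\label{gen}
(\cL\Phi)(e)=\sum_a c(\eps e,a)\,\bigl(\Phi(e+a)-\Phi(e)\bigr),
\end{equation}
where $a$ runs over the moves. We assume that $\cL$ is reversible with
respect to $\mu$, and that the rates $c(s,a)$ lie between two positive
constants independent of $L$. Then the Dirichlet form of $\cL$ lies between
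two constant multiples of
$$
\cD(\Phi)=\sum_{e\in P_L}\sum_a\mu(e)\,|\Phi(e+a)-\Phi(e)|^2 .
$$
Norms of functions are taken in $L^2(\mu)$. The generator commutes with the
translations by $Z_L$.

\begin{defin}
Let $\chi$ be a character of $Z_L$. The relaxation rate $\gamma_L(\chi)$ is
the least eigenvalue of $-\cL$ on the space of functions $\Phi$ such that
\begin{equation}\label{sector}
\Phi(e+m)=\chi(m)\Phi(e) \qquad\mbox{for all}\quad e\in P_L,\ m\in Z_L .
\end{equation}
\end{defin}

We recall the meaning of this number, see~\cite{AHHH}. Suppose that every
single-site Pauli operator is coupled to a heat bath. On an observable $X$
which commutes with all checks, the Davies generator acts by
$X\mapsto\sum_a c(s,a)(U_a^{-1}XU_a-X)$, where $s$ is the syndrome. A dressing
of a logical operator $m\in Z_L$ is an observable $X=U_m\phi(s)$. To it we
attach the function
$$
\Phi(e)=\zeta^{\langle m,e\rangle}\phi(\eps e).
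$$
This identifies the dressings of $m$ with the functions
satisfying~(\ref{sector}) for $\chi_m=\zeta^{\langle m,\cdot\rangle}$, the
Gibbs norm with the norm of $L^2(\mu)$, and the Davies generator
with~(\ref{gen}). Hence $1/\gamma_L(\chi_m)$ is the relaxation time of the
best dressing of $m$.

\subsubsection{Fragile operators}

\begin{defin}
\begin{enumerate}
\item The module of closed syndromes is
$$
C=\{s\in E\mid fs\in\eps P\ \mbox{ for some nonzero }f\in R\}.
$$
\item The module of point charges is $Q=C/\eps P$.
\item Let $\eps_C\colon P_L\to C_L$ be the map induced by
$\eps\colon P\to C$. The space of fragile operators is $F_L=\ker\eps_C$.
\end{enumerate}
\end{defin}

The map $C_L\to E_L$ need not be injective. We have
$G_L\subset F_L\subset Z_L$.

Since $E/C$ is finitely generated and torsion-free, it embeds in a free
module. So there is a matrix $\kappa$ over $R$ with $C=\ker\kappa$. Its rows
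are local relations among the checks.

We choose generators $h_1,\ldots,h_J$ of $C$. We also choose finitely many
generators $(e_i,\rho_i)$, with $e_i\in P$ and $\rho_i=(\rho_{ij})_j\in R^J$,
of the kernel of the surjection $P\oplus R^J\to C$. Thus
\begin{equation}\label{rel}
\eps e_i+\sum_j\rho_{ij}h_j=0 .
\end{equation}
The tensor product is right exact. Therefore $m\in P_L$ is fragile if and
only if
\begin{equation}\label{frag}
(m,0)=\sum_{y\in\Lambda}\sum_i\theta_{y,i}\,x^y(e_i,\rho_i)
\quad\mbox{in}\quad P_L\oplus R_L^J
\end{equation}
for some $\theta_{y,i}\in\F_p$. In particular, for a given code the space
$F_L$ can be computed in time polynomial in $L$.

\subsection{The two kinds of logical operators}

\begin{Th}\label{th1}
For every code there is $\beta_0$ such that the following statements hold
for all $L$ and all characters $\chi$ of $Z_L$. The positive constants
$c_1,c_2,c_3$ do not depend on $L$ and $\chi$.
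\begin{enumerate}
\item\label{slow} If $\chi$ is trivial on $F_L$ and $\beta\ge\beta_0$, then
$\gamma_L(\chi)\le c_1e^{-c_2L}$.
\item\label{fast} If $\chi$ is not trivial on $F_L$, then
$\gamma_L(\chi)\ge c_3$. This holds for every $\beta$, with $c_3$ depending
on $\beta$.
\end{enumerate}
\end{Th}

The character $\chi_m$ is trivial on $F_L$ if and only if $m\in F_L^\perp$.
So we call the elements of $F_L^\perp\subset Z_L$ stable logical operators.

\subsubsection{Random sets of checks}

We put $\eta=e^{-\beta}$. For a set $A$ of checks on the torus we put
$$
w(A)=\eta^{|A|}(1-\eta)^{tL^D-|A|},\qquad
P_A=\{e\in P_L\mid V(\eps e)\subset A\}.
$$
The subspace $P_A$ contains $Z_L$. We consider the random pair $(e,A)$ whose
probability is proportional to $w(A)$ if $e\in P_A$, and is zero otherwise.

\begin{prop}\label{fk}
\begin{enumerate}
\item\label{fk1} The element $e$ has the law $\mu$. Given $e$, the set $A$
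contains $V(\eps e)$ and contains every other check independently with
probability $\eta$.
\item\label{fk2} Given $A$, the element $e$ is uniform on $P_A$.
\item\label{fk3} For every $s_0\in E_L$ we have
$\sum_{s\in s_0+\eps P_L}\eta^{|s|}\le\sum_{s\in\eps P_L}\eta^{|s|}$.
\end{enumerate}
\end{prop}
\proof
We have $\sum_{A\supset V(s)}w(A)=\eta^{|s|}$. This gives the first
statement, and the second is clear. By the same formula, the left side in the
third statement equals
$$
\sum_Aw(A)\,\#\{s\in s_0+\eps P_L\mid V(s)\subset A\}.
$$
The set which is counted here is either empty or a coset of the corresponding
set for $s_0=0$. This proves the proposition.

\subsubsection{Stable operators}

We prove statement~\ref{slow} of theorem~\ref{th1}. Choose $r\ge1$ such that
the entries of $\eps$ and $\kappa$ are supported in
$B=[-r,r]^D\cap\Z^D$. We may assume that $L\ge30r$, since finitely many
values of $L$ only affect $c_1$.

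Call two sites adjacent if their distance is at most $2r$. The clusters of
$s\in\eps P_L$ are its restrictions to the connected components of its
support. We have $\kappa s=0$, and every value of $\kappa s$ depends on at
most one cluster. Hence $\kappa s_0=0$ for every cluster $s_0$.

Suppose that a cluster $s_0$ is supported in a cube of radius at most $L/5$.
We lift this cube to $\Z^D$ and obtain an element $\tilde s_0\in E$. The
$r$-neighbourhood of the lifted cube maps injectively to $\Lambda$. Therefore
$\kappa\tilde s_0=0$, i.e., $\tilde s_0\in C$. The difference of two lifted
sites has all coordinates in $(-L/2,L/2)$, so it is determined by the two
sites. Thus $\tilde s_0$ is unique up to a translation from $L\Z^D$, and its
class in $C_L$ is well defined. If every cluster of $s$ lies in such a cube,
we denote by $d(s)\in C_L$ the sum of these classes. Otherwise we put
$d(s)=0$.

We say that $s$ is good if each of its clusters has at most $L/(20r)$ sites.
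We claim that
\begin{equation}\label{dec}
d(s+\eps a)=d(s)+\eps_Ca
\qquad\mbox{for every good $s$ and every move $a$.}
\end{equation}
Let $y$ be the site of $a$, and let $\Gamma$ be the connected component of
$\supp s\cup(y+B)$ which contains $y$. The clusters of $s$ have diameter at
most $L/10$. So $\Gamma$ lies in the cube with centre $y$ and radius
$3r+L/10\le L/5$. Every cluster of $s$ and of $s+\eps a$ lies inside or
outside $\Gamma$, and the clusters outside $\Gamma$ are the same for both. We
use one lift of this cube for all clusters inside $\Gamma$. The two resulting
sums differ by $\eps\tilde a$, where $\tilde a\in P$ is the lift of $a$. This
gives~(\ref{dec}).

Next we estimate the probability that $s=\eps e$ is not good. If $s_0$ is a
cluster of $s$, then $s=s_0+s'$, where $s'\in-s_0+\eps P_L$ and
$|s|=|s_0|+|s'|$. By item~\ref{fk3} of proposition~\ref{fk}, a given $s_0$ is
a cluster with probability at most $\eta^{|s_0|}$. Put $\Delta=(4r+1)^D$.
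There are at most $L^D\Delta^{2n}$ connected sets of $n$ sites, and each of
them supports at most $p^{tn}$ elements of $E_L$. We choose $\beta_0$ so that
$\Delta^2p^te^{-\beta_0}\le1/2$. Then for $\beta\ge\beta_0$
\begin{equation}\label{peierls}
\mu\{e\mid \eps e\mbox{ is not good}\}\le L^D\sum_{n>L/(20r)}2^{-n}
\le2L^D\,2^{-L/(20r)} .
\end{equation}

Now let $\chi$ be trivial on $F_L$. The group $Z_L/F_L$ embeds in the finite
abelian group $C_L$. So there is a character $\psi$ of $C_L$ such that
$\chi=\psi\circ\eps_C$ on $Z_L$. The function
$$
\Phi(e)=\psi\bigl(\eps_Ce-d(\eps e)\bigr)
$$
satisfies~(\ref{sector}), and $|\Phi|=1$. By~(\ref{dec}), we have
$\Phi(e+a)=\Phi(e)$ whenever $\eps e$ is good. There are fewer than
$p^{2q}L^D$ moves. Hence~(\ref{peierls}) gives
$\cD(\Phi)\le8p^{2q}L^{2D}\,2^{-L/(20r)}$. Statement~\ref{slow} follows.

\subsubsection{Absorption of a charge}\label{absorb}

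We begin the proof of statement~\ref{fast}. Choose a nonzero $f\in R$ and
elements $u_j\in P$ such that $fh_j=\eps u_j$ for all $j$. We order $\Z^D$
lexicographically and divide $f$ and the $u_j$ by the least term of $f$. Then
$$
f=1-g,\qquad g=\sum_vg_vx^v,\qquad v>0\ \mbox{ for all }v\in\supp g .
$$
If $k$ is a power of $p$, then $g^k=\sum_vg_vx^{kv}$ and
\begin{equation}\label{push}
\eps(f^{k-1}u_j)=(1-g^k)h_j .
\end{equation}
So a finite error replaces $h_j$ by a bounded number of distant translates.
If we repeated this without end, we would obtain the expansion of $1/f^k$ as
an iterated Laurent series. We will stop every branch of the expansion as
soon as it can be put inside a given set of checks.

We enlarge $r$ so that $g$, $h_j$, $u_j$, $e_i$ and $\rho_i$ are also
supported in $B$, and we put $b=|B|$. Let $\nu\ge10r$ be a power of $p$. Let
$K\ge1$ be an integer, to be chosen later. We put
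$$
k_i=\nu^i\quad(1\le i\le K),\qquad k_0=M=\nu^{K+1},
$$
$$
T_i(z)=\bigcup_{v\in\supp g}(z+k_iv+B)\qquad(1\le i\le K,\ z\in\Z^D).
$$
The distance from $z$ to a point of $T_i(z)$ lies between $k_i-r$ and
$2rk_i\le\nu k_i/5$. Therefore the sets $T_i(z)$ are pairwise disjoint when
$i$ runs over $1,\ldots,K$ and $z$ runs over one coset of $M\Z^D$.

\begin{defin}
A pattern at $y\in\Z^D$ is a finite set $W\subset\Z^D$ with labels
$\lambda\colon W\to\{0,1,\ldots,K\}$ such that $W$ is the smallest set with
the following two properties:
\begin{enumerate}
\item it contains $y$,
\item together with a site $z$ of label $0$ it contains $z+Mv$ for all
$v\in\supp g$.
\end{enumerate}
The size of a pattern is the number of its sites with label $0$.
\end{defin}

A pattern of size $n$ has at most $1+bn$ sites. We can explore it starting
from $y$, reading each time the label of the least site which has been
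reached and not yet read. The resulting word of labels determines the
pattern, and no such word is a proper prefix of another one. Hence there are
at most $(K+1)^{1+bn}$ patterns of size $n$ at $y$.

Given a pattern at $y$, we define $\alpha_z\in\F_p$ for $z\in W$ by
$$
\sum_{z\in W}\alpha_zx^z=x^y+g^M\sum_{\lambda(z)=0}\alpha_zx^z .
$$
Since all exponents of $g$ are positive, this equation determines the
$\alpha_z$ one after another in increasing order. We put
\begin{equation}\label{w}
w_{y,j}=\sum_{z\in W}\alpha_zx^zf^{k_{\lambda(z)}-1}u_j\ \in P .
\end{equation}
By~(\ref{push}) we have
\begin{equation}\label{ew}
\eps w_{y,j}=x^yh_j-\sum_{\lambda(z)\ne0}\alpha_zx^zg^{k_{\lambda(z)}}h_j .
\end{equation}
The term of index $z$ in the last sum is supported in $T_{\lambda(z)}(z)$.

Let $\pi$ be a family which consists of one pattern at each $y\in B$, and let
$n(\pi)$ be the sum of their sizes. The number of families with $n(\pi)=n$ is
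at most
\begin{equation}\label{count}
(n+1)^b(K+1)^{b+bn}.
\end{equation}
We denote by $\rho_{ij}(y)$ the coefficient of $x^y$ in $\rho_{ij}$ and put
\begin{equation}\label{epi}
e_{\pi,i}=e_i+\sum_j\sum_{y\in B}\rho_{ij}(y)\,w_{y,j}\ \in P .
\end{equation}

\begin{prop}\label{comp}
There are a constant $H_0$ independent of $K$, and a constant $c_4$ depending
on $K$ and $\beta$, such that for all $L$, $\pi$, $i$ and all functions $\Phi$
on $P_L$
$$
\sum_{y\in\Lambda}\sum_e\mu(e)\,|\Phi(e+x^ye_{\pi,i})-\Phi(e)|^2
\le c_4\,(1+n(\pi))^2\,e^{\beta H_0n(\pi)}\,\cD(\Phi).
$$
\end{prop}
\proof
Put $n=n(\pi)$. Formulas~(\ref{w}) and~(\ref{epi}) express $e_{\pi,i}$ as a
sum of at most $(1+Jb)(1+n)$ blocks. A block is either $e_i$ or a scalar
multiple of a translate of some $f^{k-1}u_j$, where $k\le M$ is a power of
$p$. It is supported on at most $N=(2rM+1)^D$ sites. By~(\ref{push}), it
violates at most $tb(b+1)$ checks, and this bound does not depend on $K$.

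We apply the blocks one after another, and each block site by site. This
gives $e_{\pi,i}=a_1+\ldots+a_l$, where the summands are moves and
$l\le(1+Jb)(1+n)N$. A partial sum consists of complete blocks and a part of
one more block. So it violates at most
$$
H=H_0(1+n)+tbN,\qquad\mbox{where}\quad H_0=(1+Jb)\,tb(b+1),
$$
checks. The same bound holds for its image on the torus. Hence
$\mu(e)\le e^{\beta H}\mu(e+e')$ for every translate $e'$ of a partial sum. By
the Cauchy--Schwarz inequality and a change of variable, the left side in the
proposition is at most
$$
l\,e^{\beta H}\sum_{o=1}^l\sum_{y\in\Lambda}\sum_e
\mu(e)\,|\Phi(e+x^ya_o)-\Phi(e)|^2\le l^2e^{\beta H}\cD(\Phi).
$$
This proves the proposition.

\subsubsection{Unstable operators}

We finish the proof of statement~\ref{fast}. Put
$\delta=(1-\eta^{tb^2})^K$. This number decreases exponentially in $K$, and
$H_0$ does not depend on $K$. So we can fix $K$ such that
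\begin{equation}\label{K}
2^b\delta\le\frac12,\qquad (K+1)^b\,e^{\beta H_0}\,\delta^{1/b}\le\frac12 .
\end{equation}

Let $(e,A)$ be the random pair from proposition~\ref{fk}. We call a site of
$\Z^D$ free if all $t$ checks at its image in $\Lambda$ belong to $A$. Let
$\lambda_A(z)$ be the least $i\ge1$ such that all sites of $T_i(z)$ are free,
and let $\lambda_A(z)=0$ if there is no such $i$. These labels are periodic
with respect to $L\Z^D$. Starting from any $y$, we explore them as in
section~\ref{absorb}.

Let $n_L$ be the greatest integer with $2n_LrM<L$. We call $A$ regular if for
every $y$ the exploration meets fewer than $n_L$ labels $0$. In this case it
stops and gives a pattern at $y$.

Let $Y$ be a possible set of the first $n\le n_L$ sites of label $0$ in an
exploration from $y$. The sets $T_i(z)$ for $z\in Y$ are pairwise disjoint
and lie within distance $nrM$ of $y$. So their images in $\Lambda$ are
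pairwise disjoint too. Each of them carries at most $tb^2$ checks. By
item~\ref{fk1} of proposition~\ref{fk}, for every $e$
\begin{equation}\label{closed}
\Pr\bigl(\lambda_A(z)=0\mbox{ for all }z\in Y\bigm|e\bigr)\le\delta^{n}.
\end{equation}
The set $Y$ is determined if we know which of the at most $1+bn$ labels that
were read are zero. Therefore
$$
\Pr(A\mbox{ is not regular}\mid e)\le L^D\,2^{1+bn_L}\delta^{n_L}
\le2L^D\,2^{-n_L}.
$$
This is at most $1/2$ for all $L$ greater than some $L_0$. We may assume that
$L>L_0$. Indeed, for each of the remaining $L$ the form $\cD$ vanishes only on
constants, and a nonzero constant does not satisfy~(\ref{sector}) for a
nontrivial $\chi$. Thus for every function $\Phi$
\begin{equation}\label{half}
\|\Phi\|^2\le2\,\Ex\bigl[\mathbf 1_{A\ \mathrm{regular}}\,|\Phi(e)|^2\bigr].
\end{equation}

Now we fix a regular $A$. By periodicity, the image of $w_{y,j}$ in $P_L$
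depends only on $j$ and on the image of $y$ in $\Lambda$. So there is an
$\F_p$-linear map
$$
w_A\colon R_L^J\lto P_L
$$
which sends $x^y$ times the $j$-th basis vector to $w_{y,j}$. For
$y\in\Lambda$ we put
$$
e^A_{y,i}=x^ye_i+w_A(x^y\rho_i)\ \in P_L .
$$
By~(\ref{ew}), the difference $\eps w_{y,j}-x^yh_j$ violates only checks from
$A$. Together with~(\ref{rel}) this shows that $e^A_{y,i}\in P_A$. If
$m\in F_L$, then~(\ref{frag}) gives
$$
\sum_{y,i}\theta_{y,i}\,e^A_{y,i}=m+w_A(0)=m .
$$
Hence the span of the elements $e^A_{y,i}$ contains $F_L$.

Let $\Phi$ satisfy~(\ref{sector}), where $\chi$ is not trivial on $F_L$. The
restriction of $\Phi$ to $P_A$ is a linear combination of characters $\xi$ of
$P_A$ which extend $\chi$. Every such $\xi$ is nontrivial on at least one
$e^A_{y,i}$, and then $|\xi(e^A_{y,i})-1|\ge|\zeta-1|$. By item~\ref{fk2} of
proposition~\ref{fk} and Parseval's identity,
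\begin{equation}\label{pars}
|\zeta-1|^2\;\Ex\bigl[\,|\Phi(e)|^2\bigm|A\bigr]
\le\Ex\Bigl[\,\sum_{y,i}|\Phi(e+e^A_{y,i})-\Phi(e)|^2\Bigm|A\Bigr].
\end{equation}

We have $e^A_{y,i}=x^ye_{\pi,i}$, where $\pi$ is the family of patterns of $A$
at the sites of $y+B$, translated by $-y$. One pattern of this family has
size at least $n(\pi)/b$. We fix $e$, $y$ and $\pi$. By~(\ref{closed}), the
conditional probability that $A$ is regular and gives the family $\pi$ at $y$
is at most $\delta^{n(\pi)/b}$. We average~(\ref{pars}) over the regular sets
$A$ and use~(\ref{half}), then proposition~\ref{comp} and~(\ref{count}). We
obtain
\begin{align*}
\frac{|\zeta-1|^2}{2}\,\|\Phi\|^2
&\le\sum_i\sum_\pi\delta^{n(\pi)/b}\sum_{y\in\Lambda}\sum_e
\mu(e)\,|\Phi(e+x^ye_{\pi,i})-\Phi(e)|^2\\
&\le c_4\,\cD(\Phi)\sum_i\sum_{n\ge0}(n+1)^{b+2}(K+1)^{b+bn}
e^{\beta H_0n}\,\delta^{n/b}.
\end{align*}
The sum over $i$ is finite, and the series converges by~(\ref{K}). Neither
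depends on $L$ or $\chi$. This completes the proof of theorem~\ref{th1}.

\begin{nt}{\em
By~(\ref{dec}), the class $\eps_Ce-d(\eps e)$ does not change along a sequence
of moves as long as the syndrome is good. So every logical operator outside
$F_L$ has an energy barrier at least linear in $L$.}
\end{nt}

\begin{nt}\label{rem2}{\em
Let $\varrho$ be a ground state and $m\in F_L$. At time $T$ the state
$\varrho$ becomes $\sum_e\mu(e)\Psi_T(e)\,U_e\varrho\,U_e^{-1}$, where $\Psi_T$
is the density with respect to $\mu$ of the chain started at $0$. We have
$\|\Psi_0\|=\mu(0)^{-1/2}\le p^{qL^D}$. Only characters with $\chi(m)\ne1$
contribute to $\Psi_T(e)-\Psi_T(e-m)$. Hence the states which evolve from
$\varrho$ and from $U_m\varrho\,U_m^{-1}$ differ by at most
$2p^{qL^D}e^{-c_3T}$ in trace norm. After a time $O(L^D)$ no decoder can
distinguish them.}
\end{nt}

\subsection{Self-correcting codes}

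\subsubsection{The criterion}

\begin{Th}\label{th2}
For a code the following conditions are equivalent.
\begin{enumerate}
\item\label{a1} For every $L$ all logical operators are stable.
\item\label{a2} For every sufficiently large $L$ all logical operators are
stable.
\item\label{a3} The kernel of $\eps\colon P\to E$ is $S$, and $Q=0$.
\end{enumerate}
\end{Th}
\proof
All logical operators are stable if and only if $F_L^\perp=Z_L$, i.e.,
$F_L=G_L$. Put $N=P/S$. Then $F_L/G_L$ is the kernel of $N_L\to C_L$.
Condition~\ref{a3} says that $N\to C$ is an isomorphism, so it implies
condition~\ref{a1}. It remains to show that if $N\to C$ is not an
isomorphism, then $N_L\to C_L$ is not injective for infinitely many $L$.

Suppose that the kernel of $N\to C$ contains an element $u\ne0$. By Krull's
intersection theorem, $u\notin\gm^nN$ for some maximal ideal $\gm$ and some
$n$. The ring $R/\gm^n$ is finite. So $\gb_L\subset\gm^n$ whenever $L$ is
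divisible by the order of its group of units. For these $L$ the image of $u$
in $N_L$ is a nonzero element of the kernel.

Now suppose that $N\subset C$ and $Q=C/N\ne0$. Choose $h\in C$ whose class in
$Q$ has a prime annihilator $\gp$. We have $\gp\ne0$, because $Q$ is a torsion
module. Choose a maximal ideal $\gm\supset\gp$ at which $R/\gp$ is regular.
From now on we localize all modules at $\gm$. Then there is an element
$f\in\gp\setminus\gm^2$.

Let $L_1$ be the order of $(R/\gm)^\times$. It is prime to $p$, so the ring
$R_{L_1}$ is reduced. Therefore the elements $\tau_i=x_i^{L_1}-1$ form a
regular system of parameters at $\gm$. We write $f=\sum_ia_i\tau_i$, and we
may assume that $a_1$ is a unit. Let $k$ be a power of $p$ and $L=kL_1$. Then
$\gb_L=(\tau_1^k,\ldots,\tau_D^k)$ and
$$
f^kh=\sum_i\tau_i^ka_i^kh\ \in\ N\cap\gb_LC .
$$
If $N_L\to C_L$ is injective, then $f^kh=\sum_i\tau_i^kv_i$ with $v_i\in N$.
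Thus $\sum_i\tau_i^k(a_i^kh-v_i)=0$ in the free module $E$. The $\tau_i^k$
form a regular sequence. Hence
$$
a_1^kh-v_1\ \in\ C\cap\gm^kE\ \subset\ \gm^{k-k'}C ,
$$
where $k'$ is a constant given by the Artin--Rees lemma and $k\ge k'$. So the
class of $h$ lies in $\gm^{k-k'}Q$. This class is nonzero after localization,
since $\gp\subset\gm$. By Krull's intersection theorem, this is possible only
for finitely many $k$. This proves the theorem.

\subsubsection{Examples}\label{ex}

Suppose that $\eps$ has rank $t$, i.e., there are no local relations among
the checks. Then $C=E$ and $F_L=Z_L$. So every nontrivial logical operator
has a bounded relaxation time. This is the case for the two-dimensional toric
code, and also for the cubic code studied in~\cite{BH}, although its energy
barrier is unbounded.

Now let $f_1,\ldots,f_n$ be a regular sequence in $R$, and let
$(K_\bullet,\partial)$ be its Koszul complex. We fix $j$ with $2\le j\le n-2$
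and define a code with $P=K_j\oplus K_j$ by
$$
\sigma=\begin{pmatrix}\partial_{j+1}&0\\0&\bar\partial_j^{\,T}\end{pmatrix}.
$$
Up to signs and the order of summands, $\eps$ is the direct sum of
$\partial_j$ and $\bar\partial_{j+1}^{\,T}$. The Koszul complex is exact in
positive degrees, and its dual is exact in degrees less than $n$. Hence
$\ker\eps=S$, and the cokernel of $\eps$ embeds in a free module, so $Q=0$.
By theorem~\ref{th2}, all logical operators of every such code are stable.
The code has
$$
\dim_{\F_p}\Tor_j^R\bigl(R/(f_1,\ldots,f_n),R_L\bigr)
$$
logical qudits. For $n=4$, $j=2$ and $f_i=1-x_i$ we obtain a stack of
four-dimensional toric codes, with $6L^{D-4}$ qudits.

\subsection{The number of stable qudits}

For a general code only a part of the logical operators is stable. Let
$k(L)$ be half the rank of the symplectic form on $F_L^\perp$. The dressings
of the stable operators span an algebra which is a direct sum of matrix
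algebras of size $p^{k(L)}$. So $k(L)$ is the number of stable qudits, and the
rest of the stable information is classical.

\begin{prop}\label{tor}
Let $M$ be a finitely generated $R$-module of Krull dimension at most $d$,
where $0\le d\le D$. Then
$\sum_i\dim_{\F_p}\Tor_i^R(M,R_L)=O(L^d)$.
\end{prop}
\proof
The ideal $\gb_L$ is invariant under $GL_D(\Z)$. If $d<D$, then $M$ is killed
by a nonzero $f\in R$. After a change of basis in $\Z^D$, the monomials of $f$
have distinct degrees in $x_D$. Then $M$ is finitely generated over the
Laurent polynomials in $x_1,\ldots,x_{D-1}$. Repeating this, we may assume
that $M$ is finitely generated over
$R'=\F_p[x_1^{\pm1},\ldots,x_d^{\pm1}]$.

The groups in question are the Koszul homology of $M$ with respect to the
elements $x_i^L-1$. The homology with respect to the first $d$ of them is
$\Tor^{R'}_\bullet(M,\F_p[(\Z/L)^d])$. A fixed finite projective resolution of
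$M$ over $R'$ shows that its total dimension is $O(L^d)$. Each of the
remaining elements at most doubles the total dimension. This proves the
proposition.

\begin{Th}\label{th3}
For every code we have $k(L)=O(L^{D-4})$, and $k(L)=0$ for all $L$ if
$D\le3$. For every $D\ge4$ the exponent cannot be improved.
\end{Th}
\proof
The last assertion follows from section~\ref{ex}.

Let $\bar C$ be the module $C$ with the action of $R$ twisted by the bar. Let
$\eps_1,\ldots,\eps_{2q}\in C$ be the columns of $\eps$. We put
$$
\omega=\sum_{i,j}\Omega_{ij}\,\eps_i\otimes\eps_j\ \in\ C\otimes_R\bar C .
$$
Every $\F_p$-linear functional on $C_L$ has the form $\tr\circ\,\phi$ with
$\phi\in\Hom_R(C,R_L)$. Hence $F_L^\perp$ consists of the elements $m_\phi$
defined by $\langle m_\phi,e\rangle=\tr\phi(\eps_Ce)$ for all $e\in P_L$.
Explicitly, $m_\phi$ is $\Omega$ applied to the column
$(\overline{\phi(\eps_j)})_j$. Therefore
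$$
\langle m_\phi,m_{\phi'}\rangle
=\tr\sum_{i,j}\Omega_{ij}\,\phi(\eps_i)\,\overline{\phi'(\eps_j)}
=\tr\,(\phi\otimes\bar\phi')(\omega).
$$
It follows that $2k(L)$ is at most the rank of the linear map
\begin{equation}\label{contr}
\Hom_R(C,R_L)\lto\bar C_L,\qquad \phi\mapsto(\phi\otimes1)(\omega).
\end{equation}

The image of $\omega$ in $E\otimes\bar E$ is the matrix
$\eps\Omega\bar\eps^T=\bar\sigma^T\Omega\sigma=0$. The map
$C\otimes\bar C\to E\otimes\bar E$ is injective over the field of fractions.
So $\omega$ is a torsion element.

Let $\gp$ be a prime ideal of height at most $3$. The modules $C$ and $\bar C$
are kernels of maps between free modules. By the depth lemma and the
Auslander--Buchsbaum formula, they are free at primes of height at most $2$
and have projective dimension at most $1$ at primes of height $3$. In the
latter case we take the tensor product of their minimal free resolutions over
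$R_\gp$. It is a complex of free modules of length at most $2$, and its
homology in positive degrees has finite length. The acyclicity
lemma~\cite[lemme 1.8]{PS} says that a complex of finitely generated free
modules with this property is exact in positive degrees if its length does
not exceed the depth of the ring. So $(C\otimes\bar C)_\gp$ has positive depth
and is locally free away from the closed point. In all cases we conclude that
$(C\otimes\bar C)_\gp$ is torsion-free and that $\Tor_i^R(C,\bar C)_\gp=0$ for
$i>0$.

Thus the modules $R\omega$ and $\Tor_i^R(C,\bar C)$ for $i>0$ are supported in
codimension at least $4$. If $D\le3$, then $\omega=0$ and $k(L)=0$.

Let $D\ge4$. Choose a finite resolution $X$ of $C$ by finitely generated
projective modules. Let $\bar X$ be the twisted resolution and $X^*$ the dual
complex. Let $Y\subset X\otimes\bar X$ be the subcomplex with the same terms
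in positive degrees and with the preimage of $R\omega$ in degree $0$. Its
homology consists of the modules listed above. A lift of $\omega$ to $Y_0$
gives maps of complexes
$$
X^*\lto X^*\otimes Y\lto X^*\otimes X\otimes\bar X\lto\bar X .
$$
We take the derived tensor product with $R_L$ and pass to homology in degree
$0$. The composition becomes the map~(\ref{contr}). So this map factors
through a homology group of $(X^*\otimes Y)\otimes^{\mathbf L}_RR_L$. The
complex $X^*\otimes Y$ is bounded, and its homology modules are finitely
generated of dimension at most $D-4$. By the hyperhomology spectral sequence
and proposition~\ref{tor}, this homology group has dimension $O(L^{D-4})$.
This proves the theorem.

\begin{thebibliography}{99}

\bibitem{AFH} R.~Alicki, M.~Fannes, M.~Horodecki,
{\em On thermalization in Kitaev's 2D model},
J. Phys. A {\bf 42} (2009), 065303.

\bibitem{AHHH} R.~Alicki, M.~Horodecki, P.~Horodecki, R.~Horodecki,
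{\em On thermal stability of topological qubit in Kitaev's 4D model},
Open Syst. Inf. Dyn. {\bf 17} (2010), 1--20.

\bibitem{BGL} T.~Bergamaschi, R.~Gheissari, Y.~Liu,
{\em Rapid mixing for Gibbs states within a logical sector: a dynamical view
of self-correcting quantum memories}, preprint, 2025.

\bibitem{BCHM} H.~Bombin, R.~W.~Chhajlany, M.~Horodecki,
M.~A.~Martin-Delgado, {\em Self-correcting quantum computers},
New J. Phys. {\bf 15} (2013), 055023.

\bibitem{BH} S.~Bravyi, J.~Haah,
{\em Quantum self-correction in the 3D cubic code model},
Phys. Rev. Lett. {\bf 111} (2013), 200501.

\bibitem{BT} S.~Bravyi, B.~Terhal,
{\em A no-go theorem for a two-dimensional self-correcting quantum memory
based on stabilizer codes}, New J. Phys. {\bf 11} (2009), 043029.

\bibitem{BLPSW} B.~J.~Brown, D.~Loss, J.~K.~Pachos, C.~N.~Self,
J.~R.~Wootton, {\em Quantum memories at finite temperature},
Rev. Mod. Phys. {\bf 88} (2016), 045005.

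\bibitem{DKLP} E.~Dennis, A.~Kitaev, A.~Landahl, J.~Preskill,
{\em Topological quantum memory}, J. Math. Phys. {\bf 43} (2002),
4452--4505.

\bibitem{DS} P.~Diaconis, L.~Saloff-Coste,
{\em Comparison theorems for reversible Markov chains},
Ann. Appl. Probab. {\bf 3} (1993), 696--730.

\bibitem{ES} R.~G.~Edwards, A.~D.~Sokal,
{\em Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation
and Monte Carlo algorithm}, Phys. Rev. D {\bf 38} (1988), 2009--2012.

\bibitem{H} J.~Haah,
{\em Commuting Pauli Hamiltonians as maps between free modules},
Comm. Math. Phys. {\bf 324} (2013), 351--399.

\bibitem{Ha} M.~B.~Hastings,
{\em Topological order at nonzero temperature},
Phys. Rev. Lett. {\bf 107} (2011), 210501.

\bibitem{PS} C.~Peskine, L.~Szpiro,
{\em Dimension projective finie et cohomologie locale},
Publ. Math. IH\'ES {\bf 42} (1973), 47--119.

\bibitem{SY} K.~Siva, B.~Yoshida,
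{\em Topological order and memory time in marginally-self-correcting quantum
memory}, Phys. Rev. A {\bf 95} (2017), 032324.

\bibitem{T} K.~Temme,
{\em Thermalization time bounds for Pauli stabilizer Hamiltonians},
Comm. Math. Phys. {\bf 350} (2017), 603--637.

\bibitem{Y} B.~Yoshida,
{\em Feasibility of self-correcting quantum memory and thermal stability of
topological order}, Ann. Physics {\bf 326} (2011), 2566--2633.

\end{thebibliography}

\end{document}
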